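# Theory of entrywise graphon estimation: minimax and polynomial-time rates in the maximum norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graphon estimation is a basic problem in network analysis, in which each edge probability is an unknown smooth function of two unobserved node positions. Its minimax theory under average squared loss has been available for a decade, but the rate at which all edge probabilities can be estimated simultaneously has remained undetermined. In this work we determine that rate. For $n$ nodes, sparsity level $\rho$, Hölder smoothness $\alpha$ and latent dimension $d$, the minimax error in the maximum norm, relative to $\rho$, is of exact order $\{\log n/(n\rho)\}^{\alpha/(2\alpha+d)}\wedge 1$. No rank, eigengap, incoherence or identifiability condition is imposed. A semidefinite version of the estimator runs in polynomial time at the additional cost $(n\rho)^{-\alpha/(2\alpha+2d)}$. Under the planted dense subgraph recovery conjecture, this exponent is the best possible for polynomial-time methods. The analysis controls a noisy kernel through its double projections instead of a global norm. It also gives the entrywise minimax rates for block models and for rectangular nonparametric factor models.

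## 1. Introduction

Network data arise throughout the social and biological sciences. A standard nonparametric description attaches a latent position to each node and lets the probability of an edge be a function of the two positions. This function is called a graphon (Bickel and Chen, 2009; Lovász, 2012). The same structure underlies latent variable models for recommender systems and panel data. Since the positions are not observed, the target of estimation is the matrix $P$ of edge probabilities.

Most of the theory concerns the squared error averaged over all entries. Gao, Lu and Zhou (2015) found the minimax rate for Hölder graphons, and Klopp, Tsybakov and Verzelen (2017) extended it to sparse networks. Singular value thresholding (Chatterjee, 2015) has root mean squared error of relative order $(n\rho)^{-\alpha/(2\alpha+d)}$ (Xu, 2018). Luo and Gao (2024) gave low-degree evidence that efficient methods cannot reach the minimax rate.

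An average guarantee, however, says nothing about a specified pair of nodes. Predicting a particular link, or imputing a particular counterfactual outcome, requires a bound on each entry. For matrices of low rank, such bounds follow from entrywise eigenvector analysis under incoherence and signal strength conditions (Cape, Tang and Priebe, 2019; Abbe et al., 2020). Borgs et al. (2022) and Tang and Cape (2025) obtain entrywise bounds in latent position models under conditions on the spectrum of the kernel.

Under smoothness alone, less is known. Zhang, Levina and Zhu (2017) bound the root mean squared error of every row by $(\log n/n)^{1/4}$ for piecewise Lipschitz graphons. Zeleneev (2020) proves uniform consistency of a nearest neighbor estimator. The closest result is that of Feng (2023), whose local principal component method attains the uniform rate of nonparametric regression. It requires observable distances between rows to reveal the latent distances, and the local factors to be nondegenerate. To our knowledge, neither the minimax rate in the maximum norm over a Hölder class nor the corresponding polynomial-time rate has been established.

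Our analysis has a parallel in Zhou, Wei and Yao (2022), who studied eigenfunctions of a covariance kernel estimated from noisy, discretely observed curves. They showed that bounding the kernel error by a global norm is wasteful, because its projection on a pair of test functions has a much smaller variance. They bounded a controlled set of such projections individually and treated the remaining directions together. Our argument resembles theirs in both respects, with averaging weights in place of eigenfunctions. The new point is that the variance of a double projection is small enough to pay for a search over all such weights, so the test directions can be learned from the data.

This paper makes three contributions. First, we prove an entrywise oracle inequality for an arbitrary mean matrix, and deduce the exact minimax rate for every smoothness, latent dimension and sparsity level. Second, we construct a polynomial-time estimator under the same assumptions. Third, we show by a reduction that its exponent cannot be improved unless the planted dense subgraph recovery conjecture fails. Only this last hardness statement is conditional.

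Section 2 describes the model and the estimators. Section 3 gives the upper bounds, and Section 4 the lower bounds and the resulting phase transitions. Section 5 treats block models and rectangular arrays, and Section 6 concludes. All proofs are in the Appendix.

We write $[n]=\{1,\dots,n\}$. For a matrix $D$, $\|D\|_{\max}$ is its largest absolute entry, $\|D\|_{\rm op}$ is its operator norm, and $D_{IJ}$ is the submatrix with rows in $I$ and columns in $J$. In $\|\hat P-P\|_{\max}$ the diagonal is excluded. The relation $a\lesssim b$ means $a\le Cb$ with $C$ independent of $n$, $\rho$ and the tuning parameter $m$, and $a\asymp b$ means $a\lesssim b\lesssim a$. Throughout, $n$ is sufficiently large.

## 2. Entrywise estimation with latent positions

We observe the off-diagonal entries of a symmetric $n\times n$ matrix $A$ with mean $P$, and write $E=A-P$ for the noise. In the graphon model,

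$$P_{ij}=\rho f(\xi_i,\xi_j),\tag{1}$$

where $f$ takes values in $[0,1]$, the positions $\xi_i\in[0,1]^d$ are unobserved, and $\rho\in(0,1]$ is a known sparsity level. Each row of $A$ is thus a noisy record of the curve $\rho f(\xi_i,\cdot)$ at unknown design points.

Before stating the estimator, we explain where the difficulty lies. If the positions were known, local polynomial smoothing would express each row of $P$, up to a small uniform error, as a weighted average of about $m$ other rows. The weights would be a bounded multiple of an element of

$$\mathcal W_m=\{w:\ \|w\|_1\le 1,\ \|w\|_\infty\le 1/m\}.$$

Here $m$ is a positive integer, and the index set of $w$ will be clear from the context.

It is tempting to choose the weights by comparing rows in Euclidean distance. This does not resolve individual entries well, since two rows can differ substantially on a few columns and still be close on average. A spectral expansion meets a related obstacle: the largest entry of its tail depends on the maximum norms of the eigenvectors. Zhou, Wei and Yao (2022) assume bounded eigenfunctions and regular eigengaps, and a Hölder graphon need have neither.

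We therefore project on $\mathcal W_m$. Take disjoint node sets $I,J$ and $s,w\in\mathcal W_m$. The variances of an entry, a single projection and a double projection of the noise satisfy

$$\operatorname{Var}(E_{ij})\le\rho,\qquad \operatorname{Var}(E_{iJ}w)\le\frac{\rho}{m},\qquad \operatorname{Var}(s^\top E_{IJ}w)\le\frac{\rho}{m^2}.\tag{2}$$

The set $\mathcal W_m$ has at most $(2n)^m$ extreme points. The last bound in (2) therefore gives $|s^\top E_{IJ}w|\lesssim(\rho\log n/m)^{1/2}$ simultaneously for all $s$ and $w$. This is the same order as a single projection in one fixed direction, up to the logarithm. The operator norm gives only $(n\rho)^{1/2}/m$.

These two bounds correspond to the norms

$$\|D\|_\square=\max_{s,w\in\mathcal W_m}s^\top Dw,\qquad \|D\|_\sharp=\min_{D=B+N}\Big\{\|B\|_{\max}+\frac{\|N\|_{\rm op}}{m}\Big\}.$$

Since $\|w\|_1\le1$ and $\|w\|_2^2\le1/m$ on $\mathcal W_m$,

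$$\|D\|_\square\le\|D\|_\sharp\le\|D\|_{\max}.\tag{3}$$

The first is a cut norm (Frieze and Kannan, 1999) restricted to $m\times m$ submatrices. The second is a computable relaxation, dual to nuclear norm and $\ell_1$ constraints of the kind used for planted submatrices (Chen and Xu, 2016).

Fix $L\ge1$, a norm $\star\in\{\square,\sharp\}$, and a partition of $[n]$ into four groups of size at least $n/5$. For each pair $i<j$, take two distinct groups $I,J$ that contain neither $i$ nor $j$, and compute

$$\hat S\in\operatorname*{argmin}\big\{\|(\mathrm{Id}-S)A_{IJ}\|_\star:\ S\in\mathbb R^{I\times I}\text{ has all rows in }L\mathcal W_m\big\},\tag{4}$$

$$\hat w_j\in\operatorname*{argmin}\big\{\|\hat S(A_{Ij}-A_{IJ}w)\|_\infty:\ w\in L\mathcal W_m\big\},\tag{5}$$

$$\hat P^\star_{ij}=A_{iJ}\hat w_j,\quad\text{clipped to }[0,\rho].\tag{6}$$

Feasible points within $1/n$ of the minima suffice. Problem (5) is a linear program. For $\star=\sharp$, problem (4) is a semidefinite program, so $\hat P^\sharp$ is computable in polynomial time. For $\star=\square$, we evaluate the norm by exhaustive search. The entry $A_{ij}$ itself is never used, so (6) also predicts a withheld link.

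The rows of $\hat S$ serve as test directions. An individual row of $\hat S$ may be a poor smoother. We need only that the rows jointly detect every difference between two averages of columns.

Several ingredients have precedents. Learning a self-reproducing linear filter in a norm that makes the noise small is the principle of structure-blind denoising (Harchaoui et al., 2015). Problem (5) resembles the Dantzig selector (Candès and Tao, 2007), and (6) has the form of a synthetic control (Abadie, Diamond and Hainmueller, 2010).

## 3. Uniform convergence of edge probability estimates

We make the following assumptions.

**Assumption 1.** The matrix $P\in[0,\rho]^{n\times n}$ is symmetric. Conditionally on $P$, the variables $A_{ij}\in[0,1]$, $i<j$, are independent with means $P_{ij}$.

**Assumption 2.** Model (1) holds, and the $\xi_i$ are independent with a common density bounded below by $\kappa\in(0,1]$ on $[0,1]^d$.

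**Assumption 3.** The function $f$ is symmetric, and $f(\cdot,y)\in\mathcal H(\alpha,H)$ for every $y$. Here $\alpha,H>0$, and $\mathcal H(\alpha,H)$ consists of the functions whose partial derivatives of order $\ell=\lceil\alpha\rceil-1$ are Hölder continuous with exponent $\alpha-\ell$ and constant $H$.

Assumption 1 covers Bernoulli edges. It also covers bounded responses that are observed independently with probability $\rho$ and otherwise recorded as zero. Assumption 2 excludes isolated positions. Assumption 3 asks for smoothness in each argument separately, which is weaker than the usual joint smoothness. Distant positions may have identical or nearly identical rows.

Define the approximation error

$$b_m=\max_{V}\ \max_{u\in[n]}\ \min_{w\in L\mathcal W_m}\ \max_{v\in[n]}\Big|P_{uv}-\sum_{k\in V}w_kP_{kv}\Big|,\tag{7}$$

where $V$ ranges over the four groups. Define the stochastic errors

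$$\nu_m^\square=\sqrt{\frac{\rho\log n}{m}},\qquad \nu_m^\sharp=\sqrt{\frac{\rho\log n}{m}}+\frac{\sqrt{n\rho}}{m}.$$

Our first result uses no latent structure.

**Theorem 1.** *Let Assumption 1 hold and let $\rho^{-1}\log n\le m\le n/5$. For $\star\in\{\square,\sharp\}$, with probability at least $1-Cn^{-3}$,*

$$\|\hat P^\star-P\|_{\max}\le C_L\,(b_m+\nu_m^\star).$$

*The constant $C$ is universal, and $C_L$ depends only on $L$.*

Thus $\hat P^\square$ does as well, in order, as the usual bias and variance bound for an oracle that is given the best weights for every row. To specialize the result to graphons, put

$$r_n^\square=\Big(\frac{\log n}{n\rho}\Big)^{\alpha/(2\alpha+d)},\qquad r_n^\sharp=r_n^\square+(n\rho)^{-\alpha/(2\alpha+2d)}.$$

**Theorem 2.** *Let Assumptions 1 to 3 hold. There are constants $L_0$, depending only on $(\lceil\alpha\rceil,d)$, and $C_0$ with the following property. If $L\ge L_0$ is fixed, $n\rho\ge C_0\log n$ and $m=\lceil n(r_n^\star)^{d/\alpha}\rceil$, then*

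$$\mathbb E\|\hat P^\star-P\|_{\max}\lesssim\rho\,r_n^\star,\qquad\star\in\{\square,\sharp\}.$$

*The bound is uniform over all models satisfying the assumptions with given $(\alpha,d,H,\kappa)$.*

The rate $r_n^\square$ is the uniform rate of Stone (1982) for regression on $n\rho$ observations with a known $d$-dimensional design. Theorem 2 attains it with an unknown design, and without the additional conditions of Feng (2023).

For a dense Lipschitz graphon on $[0,1]^2$, the two rates are $(\log n/n)^{1/3}$ and $n^{-1/4}$. In this case the polynomial-time bound holds for every entry and is already smaller than the bound of Zhang, Levina and Zhu (2017) for row averages.

The tuning parameter can be chosen by the method of Lepski (1991). Let $\mathcal M$ be the set of powers of two in $[\rho^{-1}\log n,\,n/5]$, assumed nonempty, and write $\hat P_m^\star$ for the estimator with parameter $m$. Let $\hat m$ be the largest $m\in\mathcal M$ such that

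$$\|\hat P_m^\star-\hat P_{m'}^\star\|_{\max}\le4C_L\nu_{m'}^\star\quad\text{for all }m'\in\mathcal M\text{ with }m'\le m.$$

**Corollary 1.** *Under Assumption 1, with probability at least $1-Cn^{-2}$,*

$$\|\hat P^\star_{\hat m}-P\|_{\max}\lesssim\min_{m\in\mathcal M}(b_m+\nu_m^\star).$$

*In particular, the rates of Theorem 2 are attained without knowledge of $\alpha$, $d$, $H$ or $\kappa$, given upper bounds on $\alpha$ and $d$.*

## 4. Statistical and computational lower bounds

Both lower bounds come from one family of graphons. Fix a smooth function $\psi:\mathbb R^d\to[0,1]$ that is supported in $(0,1)^d$ and equals one on $[1/4,3/4]^d$. For $0<h\le1/2$, let

$$f_h(x,y)=\tfrac12+c_*h^\alpha\,\psi(x/h)\,\psi(y/h).\tag{8}$$

For a sufficiently small $c_*\in(0,1/5]$, not depending on $h$, the function $f_h$ satisfies Assumption 3. It is also jointly Hölder, so the bounds below apply to that smaller class too. In this section the positions are uniform and the edges are Bernoulli.

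**Theorem 3.** *There is $c>0$ such that, for every $\rho\in(0,1]$ and a suitable $h$, every estimator satisfies*

$$\mathbb P_{f_h}\big\{\|\hat P-P\|_{\max}\ge c\,\rho\,(r_n^\square\wedge1)\big\}\ge\tfrac12.$$

*Consequently, over the models satisfying Assumptions 1 to 3,*

$$\inf_{\hat P}\ \sup\ \mathbb E\|\hat P-P\|_{\max}\asymp\rho\,(r_n^\square\wedge1).$$

The lower bound holds even if the graphon is known. The error comes entirely from the uncertain position of a single node.

For polynomial-time estimators we use the following hypothesis. It goes back to Chen and Xu (2016) and Hajek, Wu and Xu (2015); see also Brennan, Bresler and Huleihel (2018). Schramm and Wein (2022) proved its analogue for low-degree polynomials.

**Conjecture 1 (planted dense subgraph recovery).** *Plant each of $n$ nodes independently with probability $\pi$. Independently join two planted nodes with probability $q'$ and any other pair with probability $q$, where $q\le1/2$ and $q<q'\le3q/2$. Suppose that, for a fixed $c>0$,*

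$$n^{-1/2+c}\le\pi\le n^{-c},\qquad q\ge n^{-1+c},\qquad n\pi^2(q'-q)^2/q\le n^{-c}.$$

*Then for no fixed $c'>0$ can a randomized polynomial-time algorithm output, with probability at least $1/2$ for all large $n$, a set of at least $c'n\pi$ nodes that are all planted.*

**Theorem 4.** *Let $\rho=n^{-a}$ with $0\le a<1$, and let $\gamma>0$. If Conjecture 1 holds, then no randomized polynomial-time estimator satisfies*

$$\mathbb P_f\big\{\|\hat P-P\|_{\max}\le\rho\,(n\rho)^{-\alpha/(2\alpha+2d)}n^{-\gamma}\big\}\ge\tfrac23$$

*for all large $n$ and all $f$ obeying Assumption 3.*

Comparing the two terms of $r_n^\sharp$ gives a partition of networks from sparse to dense.

**Corollary 2.** *Under Assumptions 1 to 3, with errors measured relative to $\rho$, the following hold.*

*(a) If $n\rho\lesssim\log n$, no estimator is uniformly consistent in the maximum norm.*

*(b) If $C_0\log n\le n\rho\lesssim(\log n)^{2+2\alpha/d}$, the polynomial-time estimator $\hat P^\sharp$ attains the minimax rate $r_n^\square$.*

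*(c) If $n\rho\gtrsim(\log n)^{2+2\alpha/d}$, the error of $\hat P^\sharp$ is at most of order $(n\rho)^{-\alpha/(2\alpha+2d)}$. For $\rho=n^{-a}$ with $a<1$, this exponent is optimal in polynomial time under Conjecture 1.*

The gap in (c) comes from the two ways of bounding the noise in Section 2. Double projections give the statistical limit, and the operator norm gives the conjectured computational limit.

## 5. Block models and rectangular arrays

Theorem 1 applies whenever $b_m$ can be bounded. We first consider a block model whose number of communities may diverge.

**Corollary 3.** *Let Assumption 1 hold with $P_{ij}=\rho B_{z_iz_j}$. Here the labels $z_i$ are independent and uniform on $[K]$, $K\ge2$, and $B\in[0,1]^{K\times K}$ is an arbitrary symmetric matrix. If $n\rho\ge C_0K\log n$ for a sufficiently large constant $C_0$, the minimax risk in the maximum norm is of order*

$$\rho\sqrt{K\log n/(n\rho)}.$$

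*The risk of $\hat P^\sharp$ exceeds this order by at most a multiple of $\rho K/\sqrt{n\rho}$.*

No separation between communities is assumed, so the labels need not be recoverable.

Next, consider an $n_1\times n_2$ array whose entries lie in $[0,1]$ and are conditionally independent with means $\rho f(\xi_i,\zeta_j)$, where $0\le f\le1$. The row and column positions are independent samples from densities bounded below on $[0,1]^{d_1}$ and $[0,1]^{d_2}$. Assume that $f(\cdot,y)\in\mathcal H(\alpha_1,H)$ and $f(x,\cdot)\in\mathcal H(\alpha_2,H)$ for all $x$ and $y$.

**Corollary 4.** *Let $n=n_1+n_2$ and suppose $\log n_1\asymp\log n_2$. The minimax risk for the mean array in the maximum norm is of order*

$$\rho\,\big\{(r_1\vee r_2)\wedge1\big\},\qquad r_k=\Big(\frac{\log n}{n_k\rho}\Big)^{\alpha_k/(2\alpha_k+d_k)}.$$

Entrywise completion is therefore as hard as the harder of two regression problems with known design, one along a row and one along a column.

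## 6. Conclusion and discussion

We have determined the minimax rate for estimating all edge probabilities of a smooth graphon, including its logarithmic factor. We have also given a polynomial-time estimator whose exponent is optimal under Conjecture 1. Both results rest on one design principle. The training block is searched through its double projections, while the target row and column are read along a short list of directions that are independent of their noise.

Some questions remain. Theorem 4 is conditional and does not resolve factors of order $n^{o(1)}$. We do not claim that $\hat P^\sharp$ is optimal among efficient methods for very unbalanced arrays. Finally, a large semidefinite program is expensive in practice, and a faster method with the same guarantee would be useful.

## Appendix

### Proof of Theorem 1

We condition on $P$ and fix one of the twelve ordered pairs $(I,J)$ of groups. Write $b=b_m$, $\eta=\nu_m^\square$ and $\nu=\nu_m^\star$. The condition on $m$ gives $1/n\le(\log n)/m\le\eta\le\nu$, so the optimization tolerance can be absorbed into $\eta$. Constants depend only on $L$. The proof has three steps.

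**Step 1: projections of the noise.**

**Lemma 1.** *(a) Let $V$ be a group, let $u\notin V$, and let $w\in\mathcal W_m$ be independent of $E_{uV}$. Then $|E_{uV}w|\le9\eta$ with probability at least $1-2n^{-5}$.*

*(b) With probability at least $1-Cn^{-3}$, we have $\|E_{IJ}\|_\square\le11\eta$ and $\|E_{IJ}\|_\sharp\lesssim\sqrt{n\rho}/m$.*

*Proof.* The off-diagonal entries of $E$ are centered and bounded by one. Their variances are at most $\mathbb EA_{ij}^2\le\mathbb EA_{ij}\le\rho$. We use Bernstein's inequality in the following form: a sum of independent centered variables, bounded by $a$ and with total variance at most $v$, exceeds $\sqrt{2vt}+at$ in absolute value with probability at most $2e^{-t}$.

For (a), condition on $w$ and take $a=1/m$, $v=\rho/m$ and $t=5\log n$.

For the first claim in (b), the maximum defining $\|E_{IJ}\|_\square$ is attained at extreme points of $\mathcal W_m$. These have exactly $m$ nonzero coordinates, each equal to $\pm1/m$, so there are at most $(2n)^{2m}$ pairs. For each pair take

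$$a=m^{-2},\qquad v=\rho m^{-2},\qquad t=2m\log(2n)+3\log n\le7m\log n.$$

A union bound shows that, with probability at least $1-2n^{-3}$,

$$\|E_{IJ}\|_\square\le\sqrt{14\rho\log n/m}+7(\log n)/m\le11\eta.$$

For the second claim we use Corollary 3.12 and Remark 3.13 of Bandeira and van Handel (2016). Let a symmetric $n\times n$ matrix have independent centered entries bounded by one, with row sums of variances at most $\sigma^2$. Then its operator norm exceeds $C\sigma+t$ with probability at most $ne^{-t^2/C}$, for a universal $C$.

Apply this to $E$ with its diagonal set to zero, taking $\sigma^2=n\rho$ and $t^2=4C\log n$. Since $n\rho\ge\log n$, we obtain $\|E_{IJ}\|_{\rm op}\lesssim\sqrt{n\rho}$. Finally, $\|E_{IJ}\|_\sharp\le\|E_{IJ}\|_{\rm op}/m$. ∎

Let $i\ne j$ lie outside $I\cup J$. By (7) and the symmetry of $P$, there are a matrix $S^*$ with rows in $L\mathcal W_m$ and vectors $s^*,w^*\in L\mathcal W_m$, all depending only on $P$, such that

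$$\|(\mathrm{Id}-S^*)P_{IJ}\|_{\max}\le b,\qquad\|P_{iJ}-s^{*\top}P_{IJ}\|_\infty\le b,\qquad\max_v|P_{vj}-P_{vJ}w^*|\le b.\tag{9}$$

The blocks $A_{IJ}$, $A_{Ij}$ and $A_{iJ}$ involve disjoint sets of node pairs. Hence $\hat S$ is independent of $E_{Ij}$, and $\hat w_j$ is independent of $E_{iJ}$. By Lemma 1(a) and a union bound over $O(n^2)$ events, with probability at least $1-Cn^{-3}$,

$$\|S^*E_{IJ}\|_{\max}\le9L\eta,\qquad\|\hat SE_{Ij}\|_\infty\le9L\eta,\qquad|E_{iJ}\hat w_j|\le9L\eta\tag{10}$$

for all such $i$ and $j$. From now on we work on the event where (10) and Lemma 1(b) hold.

**Step 2: what the learned directions miss.** Comparing $\hat S$ with $S^*$ in (4), and using (3), (9) and (10), gives

$$\|(\mathrm{Id}-\hat S)A_{IJ}\|_\square\le\|(\mathrm{Id}-S^*)P_{IJ}\|_{\max}+\|S^*E_{IJ}\|_{\max}+\|E_{IJ}\|_\star+\frac1n\lesssim b+\nu.$$

If $s\in\mathcal W_m$, then $\|\hat S^\top s\|_1\le L$ and $\|\hat S^\top s\|_\infty\le L/m$. Thus $\hat S^\top s\in L\mathcal W_m$, and

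$$\|\hat SE_{IJ}\|_\square\le L\|E_{IJ}\|_\square.$$

This inequality is deterministic, so the dependence of $\hat S$ on $E_{IJ}$ is harmless. Subtracting the noise yields

$$\|(\mathrm{Id}-\hat S)P_{IJ}\|_\square\lesssim b+\nu.\tag{11}$$

**Step 3: the error in one entry.** At $w=w^*$, the vector in (5) is

$$\hat S(P_{Ij}-P_{IJ}w^*)+\hat SE_{Ij}-\hat SE_{IJ}w^*.$$

Its maximum norm is at most $Lb+9L\eta+L^2\|E_{IJ}\|_\square\lesssim b+\eta$. By minimality, the same bound holds at $w=\hat w_j$.

Put $\Delta=\hat w_j-w^*\in2L\mathcal W_m$. Taking the difference of the two vectors gives $\|\hat SA_{IJ}\Delta\|_\infty\lesssim b+\eta$. Each row of $\hat S$ lies in $L\mathcal W_m$, so $\|\hat SE_{IJ}\Delta\|_\infty\le2L^2\|E_{IJ}\|_\square$. Therefore

$$\|\hat SP_{IJ}\Delta\|_\infty\lesssim b+\eta.\tag{12}$$

We now split $P_{iJ}\Delta$ into a combination of the tested directions, the untested remainder, and an approximation error:

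$$P_{iJ}\Delta=s^{*\top}\hat SP_{IJ}\Delta+s^{*\top}(\mathrm{Id}-\hat S)P_{IJ}\Delta+(P_{iJ}-s^{*\top}P_{IJ})\Delta.$$

The first term is at most $L$ times the left side of (12) in absolute value. The second is at most $2L^2$ times the left side of (11). The third is at most $2Lb$ by (9). Hence $|P_{iJ}\Delta|\lesssim b+\nu$.

Finally,

$$A_{iJ}\hat w_j-P_{ij}=E_{iJ}\hat w_j+P_{iJ}\Delta+(P_{iJ}w^*-P_{ij}).$$

By (9) and (10), the absolute value of the right side is $\lesssim b+\nu$. Clipping cannot increase the error. A union bound over the pairs $(I,J)$ completes the proof. ∎

### Proof of Theorem 2

We use a standard polynomial reproduction argument.

**Lemma 2.** *Let $\xi_1,\dots,\xi_N$, with $N\le n$, be independent with density at least $\kappa$ on $[0,1]^d$. There are $L_0=L_0(\lceil\alpha\rceil,d)$ and $c_0>0$ with the following property. If $16\log n\le m\le c_0N$, then with probability at least $1-Cn^{-3}$, every $x\in[0,1]^d$ admits $w\in L_0\mathcal W_m$ such that*

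$$\sup_{g\in\mathcal H(\alpha,H)}\Big|g(x)-\sum_{k=1}^Nw_kg(\xi_k)\Big|\lesssim(m/N)^{\alpha/d}.$$

*Proof.* Let $\mathcal P$ be the space of polynomials of degree at most $\ell$ in each variable, and let $D=(\ell+1)^d$ be its dimension. Interpolation from $\mathcal P$ on a tensor grid of $D$ points in $(0,1)^d$ is uniquely solvable.

By continuity, there are disjoint cubes $Z_1,\dots,Z_D\subset(0,1)^d$ of some side $\theta$, and a constant $L_0\ge1$, with the following property. For any $y_a\in Z_a$ and any $x\in[0,1]^d$, there are coefficients $c_a$ such that

$$\sum_a|c_a|\le L_0,\qquad p(x)=\sum_ac_ap(y_a)\quad\text{for all }p\in\mathcal P.$$

Let $R$ be the largest integer with $\kappa\theta^dR^{-d}N\ge2m$. Taking $c_0=\kappa\theta^d/2$ ensures $R\ge1$, and then $1/R\lesssim(m/N)^{1/d}$. Divide $[0,1]^d$ into $R^d$ equal cells, and place scaled copies of $Z_1,\dots,Z_D$ in each cell.

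The number of sample points in any one copy is binomial with mean at least $2m$. By Chernoff's inequality it is below $m$ with probability at most $e^{-m/4}\le n^{-4}$. There are $O(n)$ copies, so all of them contain at least $m$ points with the stated probability.

On this event, the cell containing $x$ holds $m$ disjoint interpolation configurations. Averaging their coefficient vectors gives weights $w$ with $\|w\|_1\le L_0$ and $\|w\|_\infty\le L_0/m$ that reproduce $\mathcal P$ at $x$. On that cell, Taylor's theorem approximates each $g$ by a member of $\mathcal P$ with error $O(R^{-\alpha})$. The claim follows. ∎

Write $r=r_n^\star$. Since $r\ge r_n^\square$, the choice of $m$ gives $m\rho\ge r^{-2}\log n$. If $C_0$ is large, then $r$ is small, and the conditions on $m$ in Theorem 1 and Lemma 2 hold.

Apply Lemma 2 to each group, with $g=f(\cdot,\xi_v)$. This gives $b_m\lesssim\rho(m/n)^{\alpha/d}\lesssim\rho r$ with probability at least $1-Cn^{-3}$. Also $\nu_m^\square\le\rho r$. When $\star=\sharp$, we have $r^{1+d/\alpha}\ge(n\rho)^{-1/2}$, so

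$$\sqrt{n\rho}/m\le\rho\,(n\rho)^{-1/2}r^{-d/\alpha}\le\rho r.$$

Theorem 1 now bounds the error by a multiple of $\rho r$, except on an event of probability $O(n^{-3})$. On that event the error is at most $\rho$. Since $r\ge1/n$, the bound in expectation follows. ∎

### Proof of Corollary 1

Work on the event where Theorem 1 holds for all $m\in\mathcal M$, and omit $\star$. The sequence $b_m$ is nondecreasing, while $\nu_m$ is decreasing with $\nu_{2m}\ge\nu_m/2$.

If $b_m>\nu_m$ at the smallest element of $\mathcal M$, then $b_m\gtrsim\rho$ throughout $\mathcal M$, and the claim follows from clipping. Otherwise, let $m_*$ be the largest $m\in\mathcal M$ with $b_m\le\nu_m$. For $m\le m_*$, the error of $\hat P_m$ is at most $2C_L\nu_m$. Hence $\hat m\ge m_*$, and

$$\|\hat P_{\hat m}-P\|_{\max}\le\|\hat P_{\hat m}-\hat P_{m_*}\|_{\max}+\|\hat P_{m_*}-P\|_{\max}\le6C_L\nu_{m_*}.$$

For $m\le m_*$ we have $\nu_m\ge\nu_{m_*}$. For $m\ge2m_*$ we have $b_m\ge b_{2m_*}>\nu_{2m_*}\ge\nu_{m_*}/2$. This proves the first claim.

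For the second, take $L$ at least as large as $L_0$ for all admissible $(\alpha,d)$. Use an element of $\mathcal M$ lying between $m/2$ and $m$, where $m$ is the choice in Theorem 2. ∎

### Proof of Theorem 3

**Lemma 3.** *Let $t_1,\dots,t_n\in[0,1]$ be independent and identically distributed, with $\mathbb P(t_i>0)\le\pi\le1/2$ and $\mathbb P(t_i=1)\ge c'\pi$ for a fixed $c'>0$. Let the edges be Bernoulli with*

$$P_{ij}=\rho(\tfrac12+\delta t_it_j),\qquad0<\delta\le\tfrac14.$$

*If $n\pi\to\infty$ and $n\pi\rho\delta^2\le(\log n)/20$, then for large $n$ every estimator has $\|\hat P-P\|_{\max}\ge\rho\delta/2$ with probability at least $1/2$.*

*Proof.* Let $G$ be the event that at least two of the $t_i$ equal one and at most $3n\pi/2$ of them are positive. Then $\mathbb P(G)\ge0.9$ for large $n$.

On $G$, draw $U$ uniformly from $\{i:t_i=1\}$. Reveal to the statistician the vector $t'$ obtained from $t$ by setting coordinate $U$ to zero. By exchangeability, given $G$ and $t'$, the index $U$ is uniform on $O=\{i:t_i'=0\}$. Moreover $|O|\ge n/4$.

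Let $Q_u$ be the conditional law of $A$ when $U=u$, and let $Q_0$ be its law when $t$ is replaced by $t'$. These laws differ only in row $u$. For Bernoulli laws, $\mathrm{KL}(p\,\|\,q)\le(p-q)^2/\{q(1-q)\}$. With $q=\rho/2$, this gives

$$\mathrm{KL}(Q_u\|Q_0)\le4\rho\delta^2\sum_lt_l'^2\le6n\pi\rho\delta^2\le0.3\log n.$$

By Fano's inequality, any rule identifies $U$ with conditional probability at most

$$\frac{0.3\log n+\log2}{\log(n/4)}\le0.4.$$

Choose $l$ with $t_l'=1$. If $\|\hat P-P\|_{\max}<\rho\delta/2$, then $U$ is the only $u\in O$ with $\hat P_{ul}>\rho(1+\delta)/2$, so it is identified. The error is therefore at least $\rho\delta/2$ with probability at least $0.9\times0.6>1/2$. ∎

Take $h=\frac12(r_n^\square\wedge1)^{1/\alpha}$ in (8). The model has the form in Lemma 3 with

$$t_i=\psi(\xi_i/h),\qquad\pi=h^d,\qquad c'=2^{-d},\qquad\delta=c_*h^\alpha.$$

We have $n\pi\ge2^{-d}n^{2\alpha/(2\alpha+d)}\to\infty$ and

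$$n\pi\rho\delta^2=c_*^2n\rho h^{2\alpha+d}\le(\log n)/25.$$

Lemma 3 gives the lower bound. The matching upper bound is Theorem 2 when $n\rho\ge C_0\log n$. Otherwise $r_n^\square\gtrsim1$, and the estimator $\hat P=0$ suffices. ∎

### Proof of Theorem 4

Suppose that such an estimator exists. For a small $\epsilon\in(0,\gamma/\alpha)$, put

$$h=(n\rho)^{-1/(2\alpha+2d)}n^{-\epsilon},\qquad\pi=h^d,\qquad q=\rho/2,\qquad q'=q+c_*\rho h^\alpha.$$

Since $d/(2\alpha+2d)<1/2$, we may choose $\epsilon$ so that $n^{-1/2+c}\le\pi\le n^{-c}$ for some $c>0$. Also

$$n\pi^2(q'-q)^2/q=2c_*^2\,n^{-\epsilon(2\alpha+2d)}.$$

After decreasing $c$ if necessary, these parameters satisfy the conditions of Conjecture 1.

Let $\tilde A$ be a graph from that model, with planted indicators $v_i$. Draw independent uniform points $y_i\in[0,1]^d$ and set $t_i=\psi(y_i)$. Independently for each pair, let $A_{ij}=\tilde A_{ij}$ with probability $t_it_j$, and otherwise draw $A_{ij}$ from the Bernoulli law with mean $q$. This takes polynomial time. Rounding the sampling probabilities to $O(\log n)$ bits changes the law by $o(1)$ in total variation.

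Conditionally on $(v_i,y_i)_{i\le n}$, the new edges are independent with means

$$P_{ij}=q+(q'-q)(t_iv_i)(t_jv_j).$$

For the analysis only, set $\xi_i=hy_i$ if $v_i=1$, and otherwise draw $\xi_i$ uniformly from $[0,1]^d\setminus[0,h]^d$. The $\xi_i$ are then independent and uniform on $[0,1]^d$, and $t_iv_i=\psi(\xi_i/h)$. Thus $A$ follows the graphon model with $f=f_h$.

Apply the estimator to $A$. Because $\epsilon\alpha<\gamma$, its error is less than $(q'-q)/2$ with probability at least $2/3$ for large $n$. Output every node that belongs to a pair with $\hat P_{ij}>(q+q')/2$.

When the error is that small, all output nodes are planted. The output also contains every node with $v_i=t_i=1$, provided there are at least two such nodes. Their number is at least $2^{-d-1}n\pi$ with probability tending to one. The algorithm therefore succeeds with probability $2/3-o(1)$, which contradicts Conjecture 1. ∎

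### Proofs of Corollaries 2 to 4

For Corollary 2, note that $(n\rho)^{-\alpha/(2\alpha+2d)}\lesssim r_n^\square$ if and only if $n\rho\lesssim(\log n)^{2+2\alpha/d}$. The claims then follow from Theorems 2 to 4.

For Corollary 3, take $L=1$ and $m=\lfloor n/(10K)\rfloor$. By Chernoff's inequality, each group contains at least $m$ nodes of every label with probability at least $1-Cn^{-3}$. Averaging $m$ nodes of the same label gives $b_m=0$, and Theorem 1 yields both upper bounds. For the lower bound, apply Lemma 3 with

$$t_i=\mathbf 1\{z_i=1\},\qquad\pi=1/K,\qquad\delta=\tfrac15\{K\log n/(n\rho)\}^{1/2}.$$

For Corollary 4, put $r=(r_1\vee r_2)\wedge1$. The upper bound is trivial unless $r$ is smaller than a fixed constant. In that case, regard the rows and columns as $n$ nodes, and embed the array in a symmetric matrix with zero diagonal blocks. Give each group at least a fifth of the rows and a fifth of the columns.

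Take $m=\lceil\log n/(\rho r^2)\rceil$. Since $r\ge r_k$, we have $m/n_k\lesssim r_k^{d_k/\alpha_k}$ for $k=1,2$. Apply Lemma 2 separately to the rows and the columns in each group. This gives $b_m\lesssim\rho r$, while $\nu_m^\square\le\rho r$. Theorem 1 proves the upper bound.

For the lower bound, assume without loss of generality that $r_2\ge r_1$. Let $h_k=r^{1/\alpha_k}/2$, $\pi_k=h_k^{d_k}$ and $\delta=cr$ for a small constant $c$. Take uniform positions, Bernoulli entries and

$$f(x,y)=\tfrac12+\delta\,\psi_1(x/h_1)\,\psi_2(y/h_2),$$

where $\psi_k$ is the function $\psi$ in dimension $d_k$. This $f$ has the required smoothness. Moreover $n_k\pi_k\gtrsim\log n$ for $k=1,2$, and $n_2\pi_2\rho\delta^2\le c^2\log n$.

With probability tending to one, some row and some column have $\psi$-value one, and at most $3n_k\pi_k/2$ of the values on side $k$ are positive. Reveal all column values, and hide one row with value one as in Lemma 3. The hidden row is uniform among at least $n_1/4$ candidates, and each divergence is at most

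$$6n_2\pi_2\rho\delta^2\le6c^2\log n.$$

Since $\log n_1\asymp\log n$, Fano's inequality shows that, for small $c$, the hidden row is identified with conditional probability at most $0.4$. An error below $\rho\delta/2$ would identify it, so the risk is at least a multiple of $\rho r$. ∎
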